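\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf{q}}
\newcommand{\R}{\mathbf{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\title[Spectral gaps and weighted $L^2$-(co)homology]{Spectral gaps for cubulated hyperbolic groups, the Hopf Conjecture and weighted $L^2$-(co)homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
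Let $G$ be a word hyperbolic group that acts geometrically on a CAT(0) cube complex and properly on a contractible $n$-manifold. We prove that the $L^2$-Laplacian of $G$ is invertible in every degree above $(n+1)/2$. For a closed aspherical $n$-manifold with such a fundamental group, zero then lies in the spectrum in exactly the same degrees as for real hyperbolic space. When $n$ is even, this gives the Hopf Conjecture in its strict form $(-1)^{n/2}\chi>0$. The gap also lets us pass from ordinary to weighted $L^2$-(co)homology, and we obtain the Weighted Singer Conjecture for all word hyperbolic Coxeter groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system with nerve $L$ and Davis complex $\Sigma_L$. To each positive multiparameter $\Q$ one associates the weighted $L^2$-(co)homology spaces $L^2_\Q H_j(\Sigma_L)$ of \cite{Dymara,DDJO}. For $\Q=\one$ this is ordinary $L^2$-(co)homology, and for integral $\Q$ it computes the $L^2$-Betti numbers of buildings. When $L$ triangulates $S^{n-1}$, the Weighted Singer Conjecture of \cite{DDJO} predicts that
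$$L^2_\Q H_j(\Sigma_L)=0\quad\text{for } j>\tfrac n2 \text{ and } \Q\leq\one.$$
It was proved in \cite{DDJO} for right-angled groups with $n\leq4$. Further low-dimensional cases are in \cite{Mogilski,Mogilski2,MS}. One of Mogilski's tools \cite[Lemma 4.8]{Mogilski} carries vanishing from $\Q=\one$ to $\Q\leq\one$, but only in the top degree. In lower degrees, reduced homology at $\Q=\one$ does not carry enough information. One also wants to know that zero is not in the spectrum of the Laplacian one degree higher.

The same spectral question lies behind the strict form of the Hopf Conjecture, which asserts that $(-1)^{n/2}\chi(M)>0$ for a closed negatively curved manifold $M$ of even dimension $n$. The Singer Conjecture, which asserts vanishing of the $L^2$-Betti numbers outside the middle degree, gives only the weak inequality. Strictness is known in dimension four, under pinching assumptions \cite{DX,JX}, and for K\"ahler manifolds \cite{Gromov}. Gromov's argument first proves a spectral gap outside the middle degree and then uses the fact that zero must occur somewhere in the spectrum. These proofs all depend on a Riemannian or K\"ahler metric. We obtain the gap from the fundamental group.

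Call a group \emph{cubulated hyperbolic} if it is word hyperbolic and acts properly and cocompactly on a CAT(0) cube complex. Word hyperbolic Coxeter groups are examples \cite{NR}. So are the fundamental groups of closed arithmetic hyperbolic manifolds of simplest type \cite{BHW}, of Gromov--Thurston manifolds \cite{Giralt}, and of the strict hyperbolizations treated in \cite{LR}. This article does the following.

\begin{itemize}
\item We prove a sharp spectral gap theorem for cubulated hyperbolic groups acting on manifolds.
\item We prove the strict Hopf inequality for closed aspherical manifolds with cubulated hyperbolic fundamental group. No metric or smooth structure is assumed.
\item We prove the Weighted Singer Conjecture for word hyperbolic Coxeter groups in all dimensions. The proof also covers manifolds with boundary, such as the fattened Davis complex of \cite{Mogilski}.
\end{itemize}

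After collecting definitions in Section~\ref{sec:prelim}, we show in Section~\ref{sec:form} that an intersection form with coefficients in a division ring of characteristic two is anisotropic. This gives vanishing of certain absolute and relative $L^2$-Betti numbers. Section~\ref{sec:gap} contains the main step, which turns this vanishing into invertibility. We split an arbitrary tempered representation into pieces induced from smaller subgroups and a piece that looks regular on vertex stabilizers. The outcome is our main theorem.

\begin{theorem*}[Theorem \ref{thm:gap}]
Suppose that a cubulated hyperbolic group $G$ acts properly on an acyclic $n$-manifold. Then the $L^2$-Laplacian $\Delta_j$ of $G$ is invertible for every $j>\frac{n+1}{2}$.
\end{theorem*}

Section~\ref{sec:weights} explains how a gap at $\Q=\one$ controls all smaller weights. We draw the consequences in Section~\ref{sec:apps}, beginning with closed manifolds.

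\begin{theorem*}[Theorem \ref{thm:hopf}]
Suppose that $M$ is a closed aspherical $n$-manifold with cubulated hyperbolic fundamental group. Then $\Delta_j$ is invertible on $\widetilde M$ if and only if $|j-\frac n2|>\frac12$. If $n$ is even, then $(-1)^{n/2}\chi(M)=b^{(2)}_{n/2}(\widetilde M)>0$.
\end{theorem*}

In particular, in even dimensions no finite cover of $M$ fibers over the circle. For Coxeter groups we prove the following.

\begin{theorem*}[Theorem \ref{thm:singer}]
Suppose that a word hyperbolic Coxeter group acts properly on an acyclic $n$-manifold. Then $L^2_\Q H_j(\Sigma_L)=0$ for $j>\frac n2$ and $\Q\leq\one$.
\end{theorem*}

The gap theorem fails without hyperbolicity, as $\Z^n$ shows. We do not settle the Weighted Singer Conjecture for Coxeter groups that contain $\Z^2$.

Several ideas come from earlier work. Induction along a hierarchy was applied to the Singer Conjecture by Davis--Okun \cite{DO} and Okun--Schreve \cite{OS}. The four-dimensional Singer Conjecture is treated in \cite{OpenAI}. Avramidi, Okun and Schreve studied its analogue over division rings of positive characteristic: it fails in odd characteristic \cite{AOS1,AOS2}, and characteristic two is examined in \cite{AOS3}. Anisotropy in characteristic two plays a comparable role in the work of Papadakis--Petrotou \cite{PP} on simplicial spheres. Lemma~\ref{lem:pingpong} is a variant of Powers' argument \cite{Powers}. Section~\ref{sec:weights} adapts methods of Haagerup \cite{Haagerup} and Combes--Thomas \cite{CT}.

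\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted $L^2$-(co)homology.}
We use the notation of \cite{Mogilski}. The generating set $S$ is finite, and $\Q=(q_s)_{s\in S}$ is positive and constant on conjugacy classes. We write $\R\leq\Q$ or $\R<\Q$ when the inequality holds in every coordinate. A cell $\sigma$ of $\Sigma_L$ has weight $\mu_\Q(\sigma)=q_w$, where $w$ is the shortest element whose chamber contains $\sigma$. The Hilbert space $L^2_\Q C^j$ consists of the cochains that are square summable for $\mu_\Q$. The coboundary $\delta$ has adjoint $\partial^\Q$, and $L^2_\Q H_j(\Sigma_L)$ is the reduced homology of $\partial^\Q$.

The alternating sum of the weighted Betti numbers is $1/W(\Q)$, where $W(\cdot)$ is the growth series, viewed as a rational function. If $L$ is a generalized homology $(n-1)$-sphere, then Poincar\'e duality exchanges $(j,\Q)$ with $(n-j,\Q^{-1})$. See \cite{Dymara,DDJO,Davis}.

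\subsection{Acyclic manifolds.}
Put $\F=\Z/2$. By an \emph{acyclic $n$-manifold} we mean an $\F$-acyclic space $\Omega$ without boundary that is either a topological $n$-manifold or a polyhedral homology $n$-manifold, with $n\geq1$. The interior of a contractible (homology) manifold with boundary is an example. If a group $P$ acts freely and properly on $\Omega$ and $V$ is an $\F P$-module, then Poincar\'e duality gives
\begin{equation}\label{eq:PD}
H^a_c(\Omega/P;V)\cong H_{n-a}(\Omega/P;V)=H_{n-a}(P;V).
\end{equation}
The first isomorphism is natural for inclusions of open subsets.

\subsection{Laplacians and tempered representations.}
Let $G$ act properly and cocompactly on a contractible cell complex. We say that $G$ has a \emph{gap in degree $j$} if the Laplacian $\Delta_j$ on square summable $j$-chains is invertible. Equivalently, the unreduced $L^2$-homology vanishes in degree $j$ and $\partial_j$ has closed range. This condition is invariant under bounded chain homotopy equivalence. So it is independent of the complex and unchanged on passing to a subgroup of finite index.

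A unitary representation of a group $P$ is \emph{tempered} if it extends to the reduced $C^*$-algebra $C^*_r(P)$. It is \emph{normal} if it is contained in a multiple of the regular representation $\lambda$. Both properties are preserved by restriction and induction.

\begin{lemma}\label{lem:tempered}
Suppose that $P$ has a finite classifying space, and regard $\Delta_j$ as a matrix over $\Z P$. Then $P$ has a gap in degree $j$ if and only if $\pi(\Delta_j)$ is injective for every tempered $\pi$. In that case, for every tempered $\pi$, we have $H_j(P;\pi)=0$ and the boundaries are closed in $C_{j-1}(P;\pi)$.
\end{lemma}
\begin{proof}
A positive matrix over $C^*_r(P)$ that is not invertible is annihilated by a state, so it has a kernel in the associated representation. An invertible one is invertible in every tempered representation. The last assertion follows from the Hodge decomposition.
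\end{proof}

\subsection{Cubulated hyperbolic groups.}
Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. By Agol \cite{Agol} and Haglund--Wise \cite{HW}, some subgroup $G_0$ of finite index acts freely on $X$ and embeds in a right-angled Artin group, and the quasiconvex subgroups of $G_0$ are separable. In particular, $G_0$ is residually torsion-free nilpotent \cite{DK}. Quasiconvex subgroups of $G_0$ have finite classifying spaces, and they are closed under finite intersections.

\begin{lemma}\label{lem:trees}
Given $R>0$, there are a subgroup $\Gamma\leq G_0$ of finite index and a partition of the hyperplanes of $X$ into $\Gamma$-invariant families $\mathcal{H}_1,\dots,\mathcal{H}_r$ with the following properties.
\begin{enumerate}[(i)]
\item The carriers of distinct hyperplanes in one family are more than $R$ apart.
\item The group $\Gamma$ preserves the partition of the vertices of the tree $T_i$ dual to $\mathcal{H}_i$ into even and odd ones.
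\item Distinct even vertices of $T_i$ have stabilizers with trivial intersection.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be a hyperplane with stabilizer $C\leq G_0$. The elements $g\notin C$ for which the carriers of $Y$ and $gY$ are within distance $R$ form finitely many double cosets of $C$. By separability, some subgroup of finite index contains $C$ and misses these double cosets. Do this for one $Y$ in each $G_0$-orbit, and take a normal subgroup of finite index inside all the resulting subgroups. Its orbits of hyperplanes are the families $\mathcal{H}_i$, and they satisfy (i). A further subgroup $\Gamma$ of index at most $2^r$ satisfies (ii).

If $g\neq1$ preserves two hyperplanes, then each contains a geodesic joining the two fixed points of $g$ in $\partial X$. The hyperplanes are then within a distance depending only on $X$. Since we may enlarge $R$ at the outset, we can assume that no $g\neq1$ fixes two edges of $T_i$. This gives (iii).
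\end{proof}

For $P\leq\Gamma$, write $P_v$ and $P_e$ for the stabilizers in $P$ of a vertex and an edge of $T_i$. The groups $\Gamma_v$ and $\Gamma_e$ act cocompactly on convex subsets of $X$, so $P_v$ and $P_e$ are quasiconvex whenever $P$ is.

For quasiconvex $P$, let $\kappa(P)$ be the number of trees $T_i$ in which $P$ fixes no vertex. If $\kappa(P)=0$, then $P$ has bounded orbits in $X$ and is trivial. If $P$ fixes no vertex of $T_i$, then its minimal subtree exhibits it as the fundamental group of a finite graph of groups, and $\kappa(P_v),\kappa(P_e)<\kappa(P)$.

\subsection{Division rings.}
The group algebra $\F\Gamma$ has a Hughes-free division ring of fractions $D_\Gamma$. For $P\leq\Gamma$, let $D_P$ be the division subring generated by $\F P$. We use the following facts from \cite{Hughes} and \cite[Theorem 1.2, Corollary 1.3]{JZ}.
\begin{enumerate}[(D1)]
\item If $P$ is finitely generated and $P/K\cong\Z$, then $D_P$ is the Ore division ring of the skew Laurent polynomial ring $D_K\otimes_{\F K}\F P$.
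\item The ring $D_P$ is universal: the rank of a matrix over $\F P$ is at least as large over $D_P$ as over any division ring to which $\F P$ maps.
\item If $P_1\geq P_2\geq\cdots$ are normal subgroups of $P$ with trivial intersection and torsion-free nilpotent quotients, then rank over $D_P$ is the limit of the ranks over the Ore division rings of $\F[P/P_i]$.
\end{enumerate}
A division ring generated by the image of $\F P$ is determined by its rank function \cite[Chapter 4]{Cohn}. Hence (D2) shows that $g\mapsto g^{-1}$ extends to an anti-automorphism $a\mapsto\bar a$ of $D_\Gamma$, which preserves every $D_P$. Since $\F P\to D_P$ is a ring epimorphism, $D_P\otimes_{\F P}D_P=D_P$.

The next comparison is known; compare \cite{AOS2}.

\begin{lemma}\label{lem:compare}
Let $C$ be a finite free chain complex over $\Z P$. If its $j$-th homology with coefficients in $D_P$ vanishes, then so does its $j$-th $L^2$-Betti number.
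\end{lemma}
\begin{proof}
It suffices to show that the von Neumann rank of a matrix over $\Z P$ is at least its rank over $D_P$. Take subgroups $P_i$ as in (D3). The von Neumann rank is the limit of the ranks over the Ore division rings of $\mathbb{Q}[P/P_i]$; see \cite{DLMSY}. Rows that are independent over $\F[P/P_i]$ are independent over $\Z[P/P_i]$, since a nontrivial relation can be divided by $2$ until it is nonzero modulo $2$. Now apply (D3).
\end{proof}

\section{The intersection form in characteristic two}\label{sec:form}

Throughout this section and the next, $G$ is a cubulated hyperbolic group acting properly on an acyclic $n$-manifold $\Omega$.

\subsection{Construction.}\label{sec:construction}
Choose a $G_0$-equivariant, augmentation-preserving chain map from the cellular $\F$-chains of $X$ to the singular $\F$-chains of $\Omega$. For each cube $\sigma$, choose equivariantly a relatively compact open set $O_\sigma\subset\Omega$ containing the support of the image of $\sigma$. By properness, there is an $R$ such that $O_\sigma\cap O_\tau=\emptyset$ whenever $\sigma$ and $\tau$ are more than $R$ apart. Fix $\Gamma$ and the trees $T_i$ given by Lemma~\ref{lem:trees} for this $R$.

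For an edge $e$ of $T_i$, let $O_e$ be the union of the $O_\sigma$ over the cubes in the carrier of the corresponding hyperplane. For fixed $i$ the sets $O_e$ are pairwise disjoint. Carriers are contractible, so for every $P\leq\Gamma_e$ and every $\F P$-module $V$ the map
\begin{equation}\label{eq:onto}
H_*(O_e/P;V)\longrightarrow H_*(\Omega/P;V)=H_*(P;V)
\end{equation}
is onto.

Let $P\leq\Gamma$, and let $D=D_{P'}$ with $P\leq P'\leq\Gamma$. Let $P$ act on $D$ by left multiplication and on $D\otimes_\F D$ diagonally. When $n=2k$, we combine \eqref{eq:PD}, the cup product and the map $a\otimes b\mapsto\bar ab$ to obtain the \emph{intersection form}
$$H_k(P;D)\times H_k(P;D)\longrightarrow H^n_c(\Omega/P;D\otimes_\F D)\cong H_0(P;D\otimes_\F D)\longrightarrow D.$$
It is sesquilinear for the right $D$-vector space structure on $H_k(P;D)$.

\subsection{The tensor square.}
The anti-automorphism identifies $H_*(P;D\otimes_\F D)$ with $\Tor^{\F P}_*(D,D)$.

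\begin{lemma}\label{lem:tor}
If $P\leq\Gamma$ is quasiconvex, then $\Tor_i^{\F P}(D_P,D_P)=0$ for all $i>0$.
\end{lemma}
\begin{proof}
Call a subgroup of $\Gamma$ \emph{flat} if it satisfies the conclusion. The trivial group is flat. By induction on $\kappa$, it suffices to show that a subgroup $P$ is flat if it is an amalgam or HNN extension of finitely generated flat subgroups along a flat subgroup.

For a subgroup $A\leq\Gamma$ and a $D_A$-module $N$ we have
$$\Ext^1_{\F A}(D_A,N)=\Hom_{D_A}\big(\Tor_1^{\F A}(D_A,D_A),N\big).$$
So this $\Tor_1$ vanishes if and only if every $\F A$-module that is an extension of $D_A$-modules is itself a $D_A$-module. Note also that an $\F A$-module has at most one compatible $D_A$-module structure.

Suppose that $P=A*_CB$. The ring $D_P$ is free on both sides over $D_A$, $D_B$ and $D_C$. Hence the Mayer--Vietoris sequence with coefficients in $D_P\otimes_\F D_P$ gives the vanishing for $i\geq2$.

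For $i=1$, let $\Lambda=D_A*_{D_C}D_B$ be the ring coproduct. By theorems of Cohn \cite[Chapters 4 and 5]{Cohn}, $\Lambda$ is a free ideal ring, and inverting all its full matrices produces a division ring $U$ in which every matrix over $\Lambda$ has the largest possible rank. Since $\Lambda$ maps to $D_P$, ranks over $U$ are at least ranks over $D_P$. The opposite inequality holds for matrices over $\F P$ by (D2). The image of $\F P$ generates $U$, so $U\cong D_P$.

Now let $V$ be an $\F P$-module that is an extension of $D_P$-modules. By flatness of $A$ and $B$, it is a module over $D_A$ and over $D_B$. The two structures agree on $D_C$, so $V$ is a $\Lambda$-module. Full matrices act bijectively on the submodule and on the quotient, and hence on $V$. Thus $V$ is a $U$-module, as required.

Suppose next that $P=A*_C$, and let $K$ be the kernel of the natural map $P\to\Z$. It is an increasing union of iterated amalgams of conjugates of $A$ along conjugates of $C$. Since $\Tor$ commutes with direct limits, $K$ is flat. Put $\Lambda=D_K\otimes_{\F K}\F P$. For $i>0$ we get
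$$\Tor_i^{\F P}(\Lambda,D_P)=\Tor_i^{\F K}(D_K,D_P)=0.$$
By (D1), $D_P$ is an Ore localization of $\Lambda$, hence a flat $\Lambda$-module. Tensoring with it finishes the proof.
\end{proof}

\subsection{Anisotropy.}

\begin{prop}\label{prop:aniso}
Let $P\leq\Gamma$ be quasiconvex. Then $H_j(P;D_P)=0$ for $j>\frac n2$. If $n=2k$, then every nonzero class in $H_k(P;D_P)$ has nonzero self-intersection.
\end{prop}
\begin{proof}
Put $D=D_P$ and $E=D\otimes_\F D$, and abbreviate $H^a(V)=H^a_c(\Omega/P;V)$. By Lemma~\ref{lem:tor} and \eqref{eq:PD}, we have $H^a(E)=0$ for $a<n$, while $H^n(E)\cong D$ via $a\otimes b\mapsto\bar ab$. Let $d$ be least with $H^d(D)\neq0$, and suppose that $2d\leq n$. It suffices to show that $x\cup x$ is nonzero in $H^{2d}(E)$ for every singular cocycle $x$ representing a nonzero class in $H^d(D)$. Indeed, this forces $2d=n$ and gives both assertions. The case $d=0$ is clear, so assume $d\geq1$.

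Let $\tau$ be the flip of $E$. Put $E'=\ker(1+\tau)$ and $E''=(1+\tau)E$. There are exact sequences of $\F P$-modules
\begin{equation}\label{eq:two}
0\to E'\to E\xrightarrow{1+\tau}E''\to0,\qquad 0\to E''\to E'\to D\to0,
\end{equation}
where the last map sends $a\otimes a$ to $a$.

We first claim that $H^d(E')=0$. Certainly $H^0(E')=0$. If $H^a(E')=0$ for some $a<d$, then the second sequence gives $H^a(E'')=0$, because $H^{a-1}(D)=0$. The first sequence then gives $H^{a+1}(E')=0$. This proves the claim.

Steenrod's products \cite{Steenrod} give compactly supported $E$-valued cochains $c_i=x\cup_ix$ of degree $2d-i$, for $0\leq i\leq d$. They satisfy
$$\delta c_0=0,\qquad \delta c_i=(1+\tau)c_{i-1},\qquad c_d(\sigma)=x(\sigma)\otimes x(\sigma).$$
For $1\leq i\leq d$, let $y_i\in H^{d+i}(E'')$ be the class of the cocycle $(1+\tau)c_{d-i}$.

The cochain $c_d$ is a lift of $x$ to $E'$. So $y_1$ is the image of $[x]$ under the connecting map of the second sequence in \eqref{eq:two}, and $y_1\neq0$ by the claim. For $i<d$, the connecting map of the first sequence is injective on $H^{d+i}(E'')$, because $d+i<n$. It sends $y_i$ to the class of $\delta c_{d-i}$, which is the image of $y_{i+1}$ in $H^{d+i+1}(E')$. By induction, $y_d\neq0$. Since $y_d$ is the image of $[c_0]=[x\cup x]$, we are done.
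\end{proof}

\begin{cor}\label{cor:betti}
Let $P\leq\Gamma$ be quasiconvex.
\begin{enumerate}[(i)]
\item $b_j^{(2)}(P)=0$ for $j>\frac n2$.
\item Let $e_1,\dots,e_p$ be edges of one tree $T_i$ that lie in distinct $P$-orbits. Then the mapping cone of
$$\bigoplus_{a=1}^p\Z P\otimes_{\Z P_{e_a}}C_*(P_{e_a})\longrightarrow C_*(P)$$
has vanishing $j$-th $L^2$-Betti number for $j>\frac{n+1}2$. Here $C_*(\cdot)$ denotes a finite free resolution of $\Z$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Proposition~\ref{prop:aniso} and Lemma~\ref{lem:compare}. For (ii), put $D=D_P$. Since $H_j(P;D)=0$, it is enough to prove that
\begin{equation}\label{eq:inj}
\bigoplus_aH_{j-1}(P_{e_a};D)\longrightarrow H_{j-1}(P;D)
\end{equation}
is injective. Each summand is obtained from $H_{j-1}(P_{e_a};D_{P_{e_a}})$ by extension of scalars. If $j-1>\frac n2$, then the source is zero.

The remaining case is $j-1=\frac n2$. By Proposition~\ref{prop:aniso}, the intersection form on the finite-dimensional space $H_{j-1}(P_{e_a};D_{P_{e_a}})$ has an invertible Gram matrix. So the form on $H_{j-1}(P_{e_a};D)$ is nondegenerate. The sets $O_{e_a}/P_{e_a}$ embed in $\Omega/P$ as pairwise disjoint open subsets, and they carry all of this homology by \eqref{eq:onto}. Therefore the intersection form of $P$ pulls back under \eqref{eq:inj} to the orthogonal sum of these nondegenerate forms. Hence \eqref{eq:inj} is injective.
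\end{proof}

\section{The spectral gap}\label{sec:gap}

\subsection{Singular vectors.}
For $x\in\mathbb{C}\Gamma$, write $\|x\|$ for the norm of $\lambda(x)$ and $\|x\|_2$ for the $\ell^2$-norm of $x$.

\begin{lemma}\label{lem:pingpong}
Suppose that $A,B\leq\Gamma$ are quasiconvex and $A\cap B=1$. There is a constant $c$ such that, for all $x\in\mathbb{C}A$ and $y\in\mathbb{C}B$,
$$\|xy\|\leq c\,\big(\|x\|_2\|y\|+\|x\|\,\|y\|_2\big).$$
\end{lemma}
\begin{proof}
The limit sets of $A$ and $B$ are disjoint \cite{GMRS}, so they have disjoint open neighborhoods $V_A$ and $V_B$ in the compact space $\Gamma\cup\partial\Gamma$. Each subgroup acts properly discontinuously on the complement of its limit set \cite{Tukia}. Thus there is an $N$ such that $U=\Gamma-V_A$ meets every coset $Ag$ in at most $N$ points, and $\Gamma-U\subset\Gamma-V_B$ meets every coset $Bg$ in at most $N$ points.

If $f$ is supported on $U\cap Ag$, then $\|x*f\|_2\leq\|x\|_2\|f\|_1\leq\sqrt N\|x\|_2\|f\|_2$. Summing over the cosets gives $\|\lambda(x)1_U\|\leq\sqrt N\|x\|_2$. In the same way, after taking adjoints, $\|1_{\Gamma-U}\lambda(y)\|\leq\sqrt N\|y\|_2$. Now insert $1_U+1_{\Gamma-U}$ between $\lambda(x)$ and $\lambda(y)$.
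\end{proof}

\begin{prop}\label{prop:split}
Let $\rho$ be a tempered representation of a subgroup $Q\leq\Gamma$, and fix one of the trees $T_i$. Then
$$\rho\cong\rho_0\oplus\bigoplus_v\Ind_{Q_v}^Q\rho_v,$$
where $v$ runs over representatives of the $Q$-orbits of even vertices, each $\rho_v$ is tempered, and $\rho_0$ is normal on the stabilizer in $Q$ of every even vertex.
\end{prop}
\begin{proof}
For an even vertex $v$, let $s_v$ be the projection onto the orthogonal complement of the largest normal subrepresentation of $\rho|_{Q_v}$. This complement is disjoint from the regular representation. So $0\oplus s_v$ belongs to the von Neumann algebra generated by $(\lambda\oplus\rho)(Q_v)$. By the Kaplansky density theorem, there is a net of self-adjoint elements $x_\alpha\in\mathbb{C}Q_v$ such that $\|x_\alpha\|\leq1$, $\|x_\alpha\|_2\to0$, and $\rho(x_\alpha)\to s_v$ strongly.

Let $y_\beta$ be such a net for another even vertex $v'$. We apply Lemma~\ref{lem:pingpong} to $\Gamma_v$ and $\Gamma_{v'}$, as Lemma~\ref{lem:trees}(iii) permits. Since $\rho$ is tempered, unit vectors $\xi,\eta$ satisfy
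$$|\langle\rho(y_\beta)\xi,\rho(x_\alpha)\eta\rangle|\leq\|x_\alpha y_\beta\|\leq c\,(\|x_\alpha\|_2+\|y_\beta\|_2).$$
Passing to the limit gives $s_vs_{v'}=0$.

Thus the $s_v$ are mutually orthogonal, and $\rho(g)s_v\rho(g)^{-1}=s_{gv}$ for $g\in Q$. Let $\rho_v$ be the representation of $Q_v$ on the range of $s_v$. The ranges of the $s_{gv}$, for $g\in Q$, span a copy of $\Ind_{Q_v}^Q\rho_v$. Take $\rho_0$ to be the representation on the common kernel of all the $s_v$.
\end{proof}

\subsection{Proof of the main theorem.}

\begin{theorem}\label{thm:gap}
Suppose that a cubulated hyperbolic group $G$ acts properly on an acyclic $n$-manifold. Then $G$ has a gap in every degree $j>\frac{n+1}2$.
\end{theorem}
\begin{proof}
Fix $j>\frac{n+1}{2}$. We show by induction on $\kappa(P)$ that every quasiconvex $P\leq\Gamma$ has a gap in degree $j$. The case $P=\Gamma$ is the theorem. The trivial group has a gap, so let $P\neq1$ and assume the statement for smaller values of $\kappa$.

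\smallskip\noindent\emph{Step 1. Suppose that $P$ fixes no vertex of $T_i$, and that $\pi$ is a tempered representation of $P$ that is normal on $P_v$ for every even vertex $v$. Then $H_j(P;\pi)=0$.}

The minimal subtree gives an exact sequence with finite sums
$$\bigoplus_vH_j(P_v;\pi)\to H_j(P;\pi)\to\bigoplus_eH_{j-1}(P_e;\pi)\to\bigoplus_vH_{j-1}(P_v;\pi).$$
The first term vanishes by induction and Lemma~\ref{lem:tempered}. Every edge has exactly one even endpoint. It therefore suffices to show, for each even $v$, that
$$\bigoplus_{e\ni v}H_{j-1}(P_e;\pi)\longrightarrow H_{j-1}(P_v;\pi)$$
is injective, where $e$ runs over the finitely many $P_v$-orbits of edges at $v$ in the minimal subtree.

Let $y$ be a cycle representing an element of the kernel. Then $y$ is a component of a $j$-cycle $z$ in the mapping cone of Corollary~\ref{cor:betti}(ii), formed for $P_v$ and taken with coefficients in $\pi$. The restriction of $\pi$ to $P_v$ is normal, and the $j$-th $L^2$-Betti number of the cone is zero. So $z$ is a limit of boundaries, and hence $y$ is a limit of boundaries in $\bigoplus_eC_{j-1}(P_e;\pi)$. By induction each $P_e$ has a gap in degree $j$, so these boundaries form a closed subspace. Thus $y$ is a boundary.

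\smallskip\noindent\emph{Step 2. If $Q\leq P$ is quasiconvex and $\rho$ is a tempered representation of $Q$, then $\Delta_j$ is injective in the representation $\Ind_Q^P\rho$.}

We use a second induction, on $\kappa(Q)$. If $Q$ is trivial, then $\Ind_Q^P\rho$ is a multiple of the regular representation, and Corollary~\ref{cor:betti}(i) applies. Otherwise choose a tree $T_i$ in which $Q$, and therefore $P$, fixes no vertex. Proposition~\ref{prop:split} gives
$$\Ind_Q^P\rho\cong\Ind_Q^P\rho_0\oplus\bigoplus_v\Ind_{Q_v}^P\rho_v,$$
and injectivity can be checked on each summand. Since $\kappa(Q_v)<\kappa(Q)$, the summands indexed by $v$ are covered by the second induction.

Let $v$ be any even vertex. By Mackey's formula, the restriction of $\Ind_Q^P\rho_0$ to $P_v$ is a sum of representations induced from the groups
$$P_v\cap gQg^{-1}=gQ_{g^{-1}v}g^{-1},\qquad g\in P.$$
Each inducing representation is a conjugate of the restriction of $\rho_0$ to $Q_{g^{-1}v}$, which is normal. So Step~1 applies to $\Ind_Q^P\rho_0$, and Step~2 follows.

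\smallskip
Taking $Q=P$ in Step~2 and applying Lemma~\ref{lem:tempered} completes the induction.
\end{proof}

\section{Weighted $L^2$-(co)homology}\label{sec:weights}

In this section $W$ is a word hyperbolic Coxeter group. Let $\Delta^\Q_j=\delta\partial^\Q+\partial^\Q\delta$ be the weighted Laplacian of $\Sigma_L$ in degree $j$.

\subsection{Hecke algebras.}
The elements $t_w=q_w^{-1/2}e_w$ form an orthonormal basis of the Hecke algebra $\mathbb{R}_\Q(W)$. Put $p_s=q_s^{1/2}-q_s^{-1/2}$. Then $t_xt_s=t_{xs}$ if $l(xs)>l(x)$, and $t_xt_s=t_{xs}+p_st_x$ otherwise. For right-angled groups, an inequality of the following type is proved in \cite{CKL}.

\begin{lemma}\label{lem:RD}
There is a polynomial $F$ such that $\|vf\|_\Q\leq F(R)\|v\|_\Q\|f\|_\Q$ for all $v,f\in\mathbb{R}_\Q(W)$ with $f$ supported on elements of length $R$.
\end{lemma}
\begin{proof}
For each $u$ of length $R$, fix a reduced expression $s_1\cdots s_R$ and put $r_i=s_1\cdots s_i\cdots s_1$. Expanding one letter at a time gives
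$$t_xt_u=\sum_Ip_{s_{i_1}}\cdots p_{s_{i_m}}\,t_{xr_{i_1}\cdots r_{i_m}u}.$$
The sum runs over those $I=\{i_1<\dots<i_m\}$ for which the lengths of $x$, $xr_{i_1}$, $xr_{i_1}r_{i_2},\dots$ decrease. Chen and Hu \cite[Theorems 1.4 and 1.5]{ChenHu} prove that $m\leq N$, for a constant $N$ depending only on $(W,S)$.

Apply Lemma~\ref{lem:trees} to the cube complex of \cite{NR}. It divides the walls of $\Sigma_L$ into $r$ families of pairwise disjoint walls. The walls in one family that separate $1$ from a given element are nested. So, for any $x$, at most $rR$ reflections both shorten $x$ on the right and have a wall crossed by a gallery of length $R$ starting at $1$. Let $\mathcal{D}(x)$ be the set of all elements $xr_{i_1}\cdots r_{i_m}$ that occur above, as $u$ and $I$ vary. It follows that $|\mathcal{D}(x)|\leq(rR+1)^N$.

Write $v(x)$ for the coefficient of $t_x$ in $v$, and put $g(y)=\max\{|v(x)|: y\in\mathcal{D}(x)\}$. Then $\|g\|_2^2\leq(rR+1)^N\|v\|_\Q^2$. Given $y$ and $u$, at most $(R+1)^N$ pairs $(x,I)$ satisfy $xr_{i_1}\cdots r_{i_m}=y$. With $p=\max_s\max(1,|p_s|)$, we therefore have for every $h$
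$$|\langle vf,h\rangle_\Q|\leq p^N(R+1)^N\sum_{y,u}g(y)\,|f(u)|\,|h(yu)|.$$
By the rapid decay property of hyperbolic groups \cite{dlH}, the last sum is at most a polynomial in $R$ times $\|g\|_2\|f\|_\Q\|h\|_\Q$.
\end{proof}

\begin{lemma}\label{lem:harmonic}
Suppose that $\Delta_j^\Q$ is not invertible. Then there is a nonzero $j$-cochain $\omega$ with $\delta\omega=0$ and $\partial^\Q\omega=0$ such that $\sum_\sigma\omega(\sigma)^2\mu_\Q(\sigma)^2/\mu_\R(\sigma)<\infty$ for every $\R>\Q$.
\end{lemma}
\begin{proof}
A cochain on the orbit of a cell of the base chamber is a function on $W$ that is right invariant under the stabilizer of the cell. This identifies $L^2_\Q C^j$ with a left submodule of a finite sum of copies of $L^2_\Q(W)$, up to a constant factor in the norm of each summand. The maps $\delta$ and $\partial^\Q$ commute with left multiplication by $\mathbb{R}_\Q(W)$; see \cite[Section 7]{DDJO}.

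Choose finitely supported unit cochains $\xi_i$ with $\delta\xi_i\to0$ and $\partial^\Q\xi_i\to0$ in norm. After passing to a subsequence, one fixed component $v_i\in\mathbb{R}_\Q(W)$ of $\xi_i$ has norm bounded below. Put $\omega_i=v_i^*\xi_i$.

The coefficient of $t_u$ in $v^*\eta$ is $\langle\eta,vt_u\rangle_\Q$. So Lemma~\ref{lem:RD} shows that the part of $v^*\eta$ of length $R$ has norm at most $F(R)\|v\|_\Q\|\eta\|_\Q$. Hence a subsequence of the $\omega_i$ converges pointwise to a cochain $\omega$ whose part of length $R$ has polynomially bounded norm. This gives the summability. The same bound, applied to $\delta\xi_i$ and $\partial^\Q\xi_i$, shows that $\delta\omega=0$ and $\partial^\Q\omega=0$. Finally, the coefficient of $t_1$ in the chosen component of $\omega_i$ is $\|v_i\|^2_\Q$, so $\omega\neq0$.
\end{proof}

\subsection{Changing the weight.}
Part (ii) of the next lemma extends \cite[Lemma 4.8]{Mogilski} below the top degree.

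\begin{lemma}\label{lem:perturb}
Suppose that $\Delta^\Q_{j+1}$ is invertible. Then the following hold for all $\R$ close enough to $\Q$.
\begin{enumerate}[(i)]
\item $\Delta_{j+1}^\R$ is invertible.
\item If $\R\leq\Q$ and $L^2_\Q H_j(\Sigma_L)=0$, then $L^2_\R H_j(\Sigma_L)=0$.
\item If $\R>\Q$ and $\Delta_j^\Q$ is not invertible, then $L^2_\R H_j(\Sigma_L)\neq0$.
\end{enumerate}
The required closeness is uniform as $\Q$ ranges over a compact set on which $\Delta^\Q_{j+1}$ is invertible.
\end{lemma}
\begin{proof}
Let $E_*(\Q)$ be the space of chains that are square summable for $\mu_\Q^{-1}$. Multiplication by $\mu_\Q$ identifies $(L^2_\Q C_*,\partial^\Q)$ isometrically with $(E_*(\Q),\partial)$, where $\partial$ is the ordinary boundary. It turns $\delta$ into $\delta_\Q=\mu_\Q\delta\mu_\Q^{-1}$, and $\Delta^\Q$ into $\Delta=\partial\delta_\Q+\delta_\Q\partial$. These operators are local and bounded on every $E_*(\R)$.

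The ratio of the weights of two incident cells is one of finitely many monomials. Hence, after identifying $E_*(\R)$ with $\ell^2$, the operators $\Delta$ and $\Delta^\R$ depend norm continuously on $(\Q,\R)$. This proves (i). It also shows that $\Delta$ has an inverse $A_\R$ on $E_{j+1}(\R)$ for $\R$ near $\Q$, with the stated uniformity.

The operator $A_\R$ commutes with $\partial\delta_\Q$. So any $c\in E_{j+1}(\R)$ can be written as $c=\partial\delta_\Q A_\R c+A_\R\delta_\Q\partial c$. Applying $\partial$ and passing to limits gives
\begin{equation}\label{eq:primitive}
z=\partial A_\R\delta_\Q z\quad\text{for all } z\in\overline{\partial E_{j+1}(\R)}.
\end{equation}

For (ii), let $z\in E_j(\R)\subset E_j(\Q)$ be a cycle. By hypothesis and \eqref{eq:primitive}, $z=\partial A_\Q\delta_\Q z$. Since $\Delta$ is injective on $E_{j+1}(\Q)$, we have $A_\Q\delta_\Q z=A_\R\delta_\Q z$, which lies in $E_{j+1}(\R)$. So $z$ bounds in $E_*(\R)$.

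For (iii), take $\omega$ from Lemma~\ref{lem:harmonic}. Then $z=\mu_\Q\omega$ is a nonzero cycle in $E_j(\R)$ with $\delta_\Q z=0$. By \eqref{eq:primitive}, it is not a limit of boundaries.
\end{proof}

\begin{prop}\label{prop:push}
Suppose that $W$ has a gap in every degree greater than $m$, and that $b_m^{(2)}(W)=0$. Then $L^2_\Q H_j(\Sigma_L)=0$ for $j\geq m$ and $\Q\leq\one$.
\end{prop}
\begin{proof}
Let $d=\dim\Sigma_L$. We may assume $m\leq d$. By Lemma~\ref{lem:perturb}(i), we can choose
$$\one<\Q_{m+1}<\dots<\Q_{d+1}$$
so that at each of these weights all Laplacians of degree greater than $m$ are invertible. We show by downward induction on $j>m$ that $\Delta_j^\Q$ is invertible for all $\Q\leq\Q_j$. There is nothing to prove for $j=d+1$.

Assume the statement for $j+1$. The homology in degree $j$ vanishes at $\Q_{j+1}$. Applying Lemma~\ref{lem:perturb}(ii) finitely many times along a segment, we see that it vanishes at every $\R\leq\Q_{j+1}$. Lemma~\ref{lem:perturb}(iii) now shows that $\Delta_j^\Q$ is invertible for $\Q\leq\Q_j$.

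This handles the degrees above $m$. For degree $m$, apply Lemma~\ref{lem:perturb}(ii) along segments starting at $\one$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{The Hopf Conjecture.}

\begin{theorem}\label{thm:hopf}
Suppose that $M$ is a closed aspherical topological $n$-manifold, $n\geq1$, whose fundamental group $G$ is cubulated hyperbolic. For $0\leq j\leq n$, the group $G$ has a gap in degree $j$ if and only if $|j-\frac n2|>\frac12$. If $n$ is even, then
$$(-1)^{n/2}\chi(M)=b_{n/2}^{(2)}(\widetilde M)>0.$$
\end{theorem}
\begin{proof}
All the assertions can be checked in a finite cover, so assume that $M$ is orientable. By Poincar\'e duality, a gap in degree $j$ is equivalent to a gap in degree $n-j$. Theorem~\ref{thm:gap} therefore gives a gap whenever $|j-\frac n2|>\frac12$.

We claim that some degree has no gap. Yu \cite{Yu} proved that zero lies in the spectrum of the Laplacian on $L^2$-forms of a uniformly contractible Riemannian manifold of finite asymptotic dimension. For the universal cover of a closed manifold, this is equivalent to the corresponding cellular statement \cite[Chapter 12]{Luck}. Hyperbolic groups have finite asymptotic dimension, so the claim holds when $M$ is smooth, and in particular when $n\leq3$.

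For $n\geq4$, consider $M\times S^1$. Its fundamental group is virtually compact special, hence cohomologically good \cite{Schreve}. So every cohomology class of positive degree with finite coefficients dies in a finite cover. The homotopy groups of $\mathrm{TOP}/\mathrm{O}$ are finite, so after finitely many such covers all smoothing obstructions vanish. Thus a finite cover of $M\times S^1$ is smoothable \cite{KS}. If $G$ had a gap in every degree, then so would $G\times\Z$, because Laplacians add under tensor products. This contradicts Yu's theorem and proves the claim.

If $n$ is odd, then the claim and duality show that neither of the degrees $\frac{n\pm1}2$ has a gap. If $n=2k$, then $\Delta_k$ is not invertible. But $\partial_k$ and $\partial_{k+1}$ have closed range, because of the gaps in degrees $k-1$ and $k+1$. Hence $\ker\Delta_k\neq0$. All other $L^2$-Betti numbers vanish, so $(-1)^k\chi(M)=b_k^{(2)}(\widetilde M)>0$.
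\end{proof}

\subsection{The Weighted Singer Conjecture.}

\begin{theorem}\label{thm:singer}
Suppose that a word hyperbolic Coxeter group $W$ acts properly on an acyclic $n$-manifold. Then
$$L^2_\Q H_j(\Sigma_L)=0\quad\text{for } j>\tfrac n2\text{ and }\Q\leq\one.$$
\end{theorem}
\begin{proof}
The group $W$ is cubulated \cite{NR}. Put $m=\lfloor\frac n2\rfloor+1$. By Corollary~\ref{cor:betti}(i), $b_m^{(2)}(W)=0$. By Theorem~\ref{thm:gap}, $W$ has a gap in every degree greater than $m$. Now apply Proposition~\ref{prop:push}.
\end{proof}

The theorem applies to the interior of any $n$-dimensional fattened Davis complex, by \cite[Proposition 3.3]{Mogilski}. When $\Sigma_L$ is itself a homology manifold, we can also compute the Betti numbers near $\Q=\one$.

\begin{cor}
Suppose that $W$ is word hyperbolic and that $L$ is a generalized homology $(n-1)$-sphere.
\begin{enumerate}[(i)]
\item $L^2_\Q H_j(\Sigma_L)$ vanishes if $j>\frac n2$ and $\Q\leq\one$, or if $j<\frac n2$ and $\Q\geq\one$.
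\item If $n=2k$ and $\Q$ is close to $\one$, then $L^2_\Q H_*(\Sigma_L)$ is concentrated in degree $k$, and $L^2_\Q b_k(\Sigma_L)=(-1)^k/W(\Q)>0$.
\item If $n=2k+1$ and $q<1$ is a single parameter close to $1$, then $L^2_qH_*(\Sigma_L)$ is concentrated in degree $k$, and $L^2_qb_k(\Sigma_L)=(-1)^k/W(q)>0$.
\end{enumerate}
\end{cor}
\begin{proof}
Here $\Sigma_L$ is a contractible homology $n$-manifold \cite{Davis}. Part (i) follows from Theorem~\ref{thm:singer} and duality.

By Theorem~\ref{thm:gap}, duality and Lemma~\ref{lem:perturb}(i), $\Delta_j^\Q$ is invertible for $|j-\frac n2|>\frac12$ and $\Q$ near $\one$. Together with (i), this gives the concentration statements, and the formulas follow from the Euler characteristic.

The rational function $1/W$ is not identically zero, which gives positivity in (iii). In (ii), by continuity, it suffices to prove positivity at $\Q=\one$. If it failed, then $\Delta_k^{\one}$ would be injective with closed range, and hence invertible. All the Laplacians would then be invertible near $\one$, and $1/W$ would vanish on an open set. This is a contradiction.
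\end{proof}

\begin{remark}
By \cite{DDJO}, part (i) has the following consequence. Let $(W,S)$ be as in the corollary. A locally finite building of this type with a chamber transitive automorphism group has no reduced $L^2$-cohomology below the middle dimension, whatever its thickness.
\end{remark}

\end{document}
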